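\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
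\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\rk}{rk}

\title{The Hodge diamond of the moduli spaces of stable bundles on a curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 14H60. Secondary: 14C30, 14D20, 14F45.}
\keywords{Moduli space, stable bundle, Hodge numbers, generalized
parabolic bundle, exceptional object, Farey fractions.}

\begin{document}

\begin{abstract}
We determine which Hodge numbers of the moduli space of stable bundles
of rank $r$ and fixed determinant of degree $d$ on a curve of genus
$g\geq 2$ are non-zero, for every $g$ and all coprime $r$ and $d$.
The width of the Hodge diamond is given by an explicit fractal function
of the slope $d/r$, of the same kind as the Dr\'ezet--Le Potier curve
for the projective plane. Its graph has one notch for each rational
number. The tips of the notches correspond to exceptional pairs
$(r,d)$, whose ranks solve Pell equations. The proof translates the
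question into an existence problem for semistable generalized parabolic
bundles on the projective line, and solves that problem.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Fix a smooth complex projective curve $X$ of genus $g\geq2$ and coprime
integers $r\geq 1$ and $d$. We write $M(r,d)$ for the moduli space of
stable bundles of rank $r$ and degree $d$ on $X$, and
$N(r,d)\subset M(r,d)$ for the locus of bundles with a given
determinant. Both are smooth and projective, and
$\dim N(r,d)=(r^2-1)(g-1)$.

The Betti numbers of these spaces satisfy a recursion due to Harder and
Narasimhan, Desale and Ramanan, and Atiyah and Bott \cite{HN,DR,AB},
which was solved by Zagier \cite{Za}. The corresponding formulas for
Hodge numbers and motives are in \cite{EK,dB}; see \cite{LS} for other
structure groups. A second approach uses the flips between moduli
spaces of pairs. It was carried out in rank $3$ by Mu\~noz \cite{Mu},
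and the motives of the spaces of pairs of any rank are computed in
\cite{MR}.

These formulas are alternating sums of rational functions, with so much
cancellation that they do not show which Hodge numbers are zero. In
particular they do not show the \emph{level} of $N(r,d)$, that is, the
largest value of $p-q$ with $h^{p,q}\neq0$. The level is $g-1$ in
rank $2$ and $2g-2$ in rank $3$, as one sees from the decompositions
into symmetric products of $X$ in \cite{GL,FHP}. We are not aware of
an answer in general rank. Here we give one, and we find that the
simple pattern of ranks $2$ and $3$ does not continue.

To state it, define $\theta>0$ by $\cosh\theta=\sqrt g$. For
$a\in\QQ$ let $k_a\geq1$ be its denominator, and put
$y_a=\coth(k_a\theta)$. Two rationals $a<b$ are \emph{neighbours} if
$b-a=1/(k_ak_b)$. There is a unique function $a\mapsto\mu_a$ on $\QQ$
such that $\mu_0=0$ and
\begin{equation}\label{eqn:mu}
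 \mu_b-\mu_a=(g-1)(y_ay_b-1)\qquad\text{for all neighbours } a<b
\end{equation}
(Lemma \ref{lem:mu}). For $x\in\RR$ set
\begin{equation}\label{eqn:Lambda}
 \Lambda_a(x)=\frac{\tanh (k_a\theta)}{\tanh\theta}\,
 \big(g-1+|x-\mu_a|\big),\qquad
 \Lambda(x)=\inf_{a\in\QQ}\Lambda_a(x).
\end{equation}
Let $r_k$ be the integer $\sinh(k\theta)/\sinh\theta$ for $k$ odd, and
$\sinh(k\theta)/(\sqrt g\,\sinh\theta)$ for $k$ even. We call $(r,d)$
\emph{exceptional} if $r=r_{k_a}$ and $d/r=\mu_a$ for some $a\in\QQ$.
For example, $a=\frac12,\frac13,\frac14$ give the exceptional pairs
$$
 (2,1),\qquad (4g-1,\,2g-1),\qquad (8g-4,\,4g-3).
$$
Our main results are the following.

\begin{theorem}\label{thm:main-1}
Let $\gcd(r,d)=1$. Put $\gamma(n)=\sum_{j=1}^n\lceil j/g\rceil$ and
$$
 \ell(r,d)=\begin{cases}
 \lfloor r\Lambda(d/r)\rfloor-g+1&\text{if $(r,d)$ is exceptional,}\\
 \lfloor r\Lambda(d/r)\rfloor-g&\text{otherwise.}
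 \end{cases}
$$
Let $n=p-q\geq0$. Then $h^{p,q}(N(r,d))\neq0$ if and only if
$$
 n\leq \ell(r,d),\qquad q\geq\gamma(n),\qquad
 p\leq (r^2-1)(g-1)-\gamma(n).
$$
In particular, $\ell(r,d)$ is the level of $N(r,d)$. For
$0\le n\leq\ell(r,d)$, the Hodge number on the boundary of the diamond
is $h^{n+\gamma(n),\gamma(n)}=\binom gj$, where $j$ is the remainder
of $n$ modulo $g$.
\end{theorem}

\begin{theorem}\label{thm:main-2}
The intervals $I_a=\{x : |x-\mu_a|<(g-1)(y_a-1)\}$, $a\in\QQ$, are
pairwise disjoint, and the complement of their union has measure zero.
On $I_a$ we have $\Lambda=\Lambda_a<\sqrt{g(g-1)}$, and on the
complement $\Lambda=\sqrt{g(g-1)}$.
\end{theorem}

So the graph of $\Lambda$ is a horizontal line into which one V-shaped
notch has been cut for each rational number. The notch $I_0$ gives
$$
 \ell(r,d)=(r-1)(g-1)+d-1\qquad\text{for}\quad
 0<\frac dr<\sqrt{g(g-1)}-(g-1),
$$
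a range which always contains $0<d/r<\sqrt2-1$. In genus $2$, for
instance, we have
$$
\begin{array}{c|cccccccc}
 (r,d)&(2,1)&(3,1)&(5,1)&(5,2)&(7,3)&(9,4)&(11,5)&(12,5)\\ \hline
 \ell(r,d)&1&2&4&5&8&10&13&15
\end{array}
$$

Theorem \ref{thm:main-1} gives a sharp vanishing statement for products
of the odd generators of the cohomology ring. It also gives a lower
bound for the dimension of the largest piece in any decomposition of
the motive or of the derived category of $N(r,d)$ (Corollary
\ref{cor:final}). Decompositions into symmetric products are known for
the motive in ranks $2$ and $3$ \cite{GL,FHP} and for the derived
category in rank $2$ \cite{TT,Te}. They are expected in higher rank
\cite{GL,XY}, but we do not construct them.

The proof has two steps. First we write $h^{p,q}(M(r,d))$ as a sum of
Betti numbers of moduli spaces of generalized parabolic bundles on
$\PP^1$. These objects were introduced by Bhosle \cite{Bh} to study
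sheaves on nodal curves, and they underlie the factorization of theta
functions in \cite{NR}. Then we decide which of the relevant moduli
spaces are non-empty. For this we follow the strategy of Dr\'ezet and
Le Potier \cite{DLP}: the Harder--Narasimhan filtration of a generic
object produces an obstruction, and the obstructions that matter come
from a tree of exceptional objects. Our bases of exceptional classes
are analogous to the three-block collections of \cite{KN}.

\section{Hodge polynomials}\label{sec:hodge}

We use the Hodge polynomial $e(Z)$ of a complex variety with the sign
convention of \cite{Mu}, so that $e(Z)=\sum h^{p,q}(Z)u^pv^q$ for $Z$
smooth and projective. Put $L=uv$. The invariant $e$ extends to stacks
of finite type with affine stabilizers, and to stacks stratified by
such pieces with dimensions tending to $-\infty$. It then takes values
in the completion of $\ZZ[u^{\pm1},v^{\pm1}]$ in the direction of
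negative total degree \cite{BD,GHS}. It is additive for
stratifications. A vector bundle stack of rank $m\in\ZZ$ multiplies it
by $L^m$, and the Grassmann bundle of a vector bundle multiplies it by
the Hodge polynomial of the fibre.

Let $\cB_X(r,d)$ be the stack of bundles of rank $r$ and degree $d$ on
$X$, and $\cB^{ss}_X(r,d)$ its semistable part. We shall need the
following known facts.

\begin{enumerate}
\item For a curve of any genus $g\geq0$, the stack $\cB_X(r,d)$ is
smooth and irreducible of dimension $(g-1)r^2$, and \cite{BD,GHS}
$$
 e(\cB_X(r,d))=L^{(g-1)(r^2-1)}\frac{(1+u)^g(1+v)^g}{L-1}
 \prod_{i=2}^r\frac{(1+uL^{-i})^g(1+vL^{-i})^g}{(1-L^{-i})(1-L^{1-i})}.
$$
As $(1+uL^{-i})(1+vL^{-i})=L^{1-2i}(1+uL^{i-1})(1+vL^{i-1})$, this gives
\begin{equation}\label{eqn:handle}
 e(\cB_X(r,d))=e(\cB_{\PP^1}(r,d'))\prod_{i=0}^{r-1}(1+uL^i)^g(1+vL^i)^g
\end{equation}
for all $d$ and $d'$.

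\item Write $\chi_X((r,d),(r',d'))=(1-g)rr'+rd'-r'd$. The
Harder--Narasimhan stratification gives
\begin{equation}\label{eqn:HNX}
 e(\cB_X(r,d))=\sum L^{-\sum_{i<j}\chi_X(\tau_j,\tau_i)}
 \prod_i e(\cB_X^{ss}(\tau_i)),
\end{equation}
where the sum is over all decompositions $(r,d)=\tau_1+\dots+\tau_s$
with positive ranks and strictly decreasing slopes. These equations
determine $e(\cB^{ss}_X(r,d))$ by induction on $r$.

\item If $\gcd(r,d)=1$, then $e(M(r,d))=(L-1)\,e(\cB_X^{ss}(r,d))$, and
\cite{HN,AB,EK}
\begin{equation}\label{eqn:MN}
 e(M(r,d))=(1+u)^g(1+v)^g\,e(N(r,d)).
\end{equation}

\item The Gaussian binomial theorem says that
$$
 \prod_{j=0}^{2r-1}(1+zL^j)=\sum_{k=0}^{2r} L^{k(k-1)/2}e(\Gr(k,2r))\,z^k .
$$
Taking $z=uL^{-r}$ and $k=r+j$, we obtain
\begin{equation}\label{eqn:Jacobi}
 \prod_{i=0}^{r-1}(1+uL^i)(1+vL^i)=
 \sum_{j=-r}^r u^{j(j+1)/2}\,v^{j(j-1)/2}\,e(\Gr(r+j,2r)).
\end{equation}
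\end{enumerate}

\section{Moduli spaces of generalized parabolic bundles}\label{sec:gpb}

\subsection{Generalized parabolic bundles}

Choose $2g$ distinct points $x_i,x_i'\in\PP^1$, $1\le i\le g$. A
\emph{generalized parabolic bundle} (GPB) $\cE=(E,F_1,\dots,F_g)$ is a
vector bundle $E$ on $\PP^1$ together with subspaces
$F_i\subset E_{x_i}\oplus E_{x_i'}$ of arbitrary dimensions. Write
$Q_i=(E_{x_i}\oplus E_{x_i'})/F_i$. The \emph{class} of $\cE$ is
$\al=(r,d,w)\in\ZZ\oplus\ZZ\oplus\ZZ^g$, where
$$
 r=\rk E,\qquad w_i=\dim F_i-r,\qquad d=\deg E+n(w),\qquad
 n(w)=\sum_i w_i .
$$
Thus $|w_i|\leq r$. We put $r(\al)=r$ and $\mu(\al)=d/r$. A morphism of
GPBs is a map of bundles which respects the subspaces. A subbundle
$E'\subset E$ carries the subspaces induced by the $F_i$, and $E/E'$
carries their images. Classes are additive for these exact sequences.
We call $\cE$ \emph{semistable} (resp.\ \emph{stable}) if every proper
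non-zero subbundle has slope at most (resp.\ less than) that of $\cE$.

Let $\nu:\PP^1\to Y$ be the map to the nodal curve obtained by gluing
$x_i$ to $x_i'$ for every $i$. Following \cite{Bh}, set
$$
 \cK(\cE)=\ker\Big(\nu_*E\to\bigoplus_i Q_i\Big).
$$
This is a torsion-free sheaf of rank $r$ and Euler characteristic
$d+r(1-g)$. The functor $\cK$ is faithful and exact, and it takes
families to flat families. Subbundles of $E$ and saturated subsheaves
of $\cK(\cE)$ both correspond to subspaces of the generic fibre. So
$\cE$ is (semi)stable if and only if $\cK(\cE)$ is. By the theory for
sheaves \cite{HL}, semistability is an open condition, each GPB has a
unique Harder--Narasimhan filtration, and the type of this filtration
stratifies any family. Also, a semistable GPB has a filtration with
stable factors of the same slope.

\subsection{Morphisms and extensions}

For $\al=(r,d,w)$ and $\al'=(r',d',w')$ in $\RR^{g+2}$, define
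$$
 B(\al,\al')=w\cdot w'-(g-1)rr',\qquad \la\al,\al'\ra=rd'-r'd,
$$
$$
 \chi(\al,\al')=B(\al,\al')+\la\al,\al'\ra .
$$
For GPBs $\cE,\cE'$ of classes $\al,\al'$, Riemann--Roch on $\PP^1$
gives
\begin{equation}\label{eqn:chi}
 \chi(\al,\al')=\chi(E^*\otimes E')-\sum_i\dim\Hom(F_i,Q_i').
\end{equation}
Since $\Hom(\cE,\cE')$ is the kernel of
$\Hom(E,E')\to\bigoplus\Hom(F_i,Q_i')$, we have
\begin{equation}\label{eqn:hom}
 \dim\Hom(\cE,\cE')\geq\chi(\al,\al').
\end{equation}

\begin{definition}
Two vectors $\al,\al'$ of positive rank are \emph{compatible} if
$B(\al,\al')\leq|\la\al,\al'\ra|$. When $\mu(\al)\geq\mu(\al')$, this
means that $\chi(\al,\al')\leq0$.
\end{definition}

We call a class \emph{stable} (resp.\ \emph{semistable}) if it is the
class of some stable (resp.\ semistable) GPB.

\begin{lemma}\label{lem:compatible}
Two semistable classes of different slopes are compatible. Two distinct
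stable classes are compatible.
\end{lemma}

\begin{proof}
There is no non-zero map from a semistable sheaf on $Y$ to one of
smaller slope, so the first statement follows from (\ref{eqn:hom}). Let
$\cE,\cE'$ be stable of the same slope, with $B(\al,\al')>0$. By
(\ref{eqn:hom}) there are non-zero maps in both directions. They induce
isomorphisms between the stable sheaves $\cK(\cE)$ and $\cK(\cE')$, so
their compositions are non-zero scalars. Hence $\cE\cong\cE'$.
\end{proof}

Let $\al=(r,d,w)$ be integral, with $r\geq1$ and $|w_i|\leq r$. The
stack $\cG_\al$ of GPBs of class $\al$ is a fibre product of $g$
Grassmann bundles over $\cB_{\PP^1}(r,d-n(w))$. It is smooth and
irreducible of dimension $-\chi(\al,\al)$. Let $\cG^{ss}_\al$ be its
semistable part.

The extensions $0\to\cE'\to\cE\to\cE''\to0$ of given GPBs are described
as follows. The extensions of $E''$ by $E'$ form a vector bundle stack
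of rank $-\chi(E''^*\otimes E')$. For each of them, the possible $F_i$
form a torsor under $\Hom(F_i'',Q_i')$. By (\ref{eqn:chi}), the total
relative dimension is $-\chi(\al'',\al')$. So the Harder--Narasimhan
stratification gives
\begin{equation}\label{eqn:HNG}
 e(\cG_\al)=\sum L^{-\sum_{i<j}\chi(\al_j,\al_i)}\prod_i e(\cG^{ss}_{\al_i}),
\end{equation}
where the sum is over $\al=\al_1+\dots+\al_s$ with
$\mu(\al_1)>\dots>\mu(\al_s)$. A non-empty stratum of this type has
codimension
\begin{equation}\label{eqn:codim}
 -\sum_{i<j}\chi(\al_i,\al_j).
\end{equation}
Only finitely many $w$ occur in each rank, so the convergence of
(\ref{eqn:HNG}) is the same as that of (\ref{eqn:HNX}).

The next statement is modelled on \cite{DLP}.

\begin{proposition}\label{prop:criterion}
Let $\al=(r,d,w)$ be integral, with $r\geq1$ and $|w_i|\leq r$. If
$\al$ is not semistable, then there is a stable class $\be$, with
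$r(\be)<r$ and $\mu(\be)\neq\mu(\al)$, which is not compatible
with $\al$.
\end{proposition}

\begin{proof}
Let $(\al_1,\dots,\al_s)$, $s\geq2$, be the type of the dense stratum
of $\cG_\al$. By Lemma \ref{lem:compatible}, $\chi(\al_i,\al_j)\leq0$
for $i<j$. By (\ref{eqn:codim}), all these numbers are zero. In
particular $B(\al_1,\al_s)=|\la\al_1,\al_s\ra|>0$. By the
Cauchy--Schwarz inequality in $\RR^g$, either $B(\al_1,\al_1)>0$ or
$B(\al_s,\al_s)>0$.

In the first case $\chi(\al_1,\al)=B(\al_1,\al_1)>0$. Now $\al_1$ is a
sum of stable classes of slope $\mu(\al_1)>\mu(\al)$, and one of them,
$\be$, has $\chi(\be,\al)>0$. In the second case
$\chi(\al,\al_s)>0$, and we use a stable factor of $\al_s$.
\end{proof}

\subsection{The coprime case}

The following moduli spaces are essentially those of \cite{Bh}. As we
need all values of $\dim F_i$, we include a construction.

\begin{lemma}\label{lem:projective}
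Let $\al=(r,d,w)$ be a semistable class with $\gcd(r,d)=1$. Then
$\cG_\al^{ss}\cong G_\al\times B\CC^*$, where $G_\al$ is a smooth
connected projective variety of dimension $(g-1)r^2+1-|w|^2$.
\end{lemma}

\begin{proof}
The stable sheaves on $Y$ of rank $r$ and Euler characteristic
$d+r(1-g)$ have a fine projective moduli space $U$ \cite[Chapter 4]{HL}.
Let $D=\sum(x_i+x_i')$, so that $\mathfrak c=\nu_*\cO(-D)$ is the ideal
of the nodes. A GPB gives the pair $\cA=\nu_*(E(-D))\subset\cK=\cK(\cE)$.
Here $\cK/\cA$ has length $r+w_i$ at the $i$-th node,
$\mathfrak c\cK\subset\cA$, and $\cA$ is a $\nu_*\cO$-module.
Conversely, such a pair determines $E$, and determines the $F_i$ by
$\bigoplus F_i=\cK/\cA\subset E|_D$. Both constructions work in flat
families.

Near a node let $t\in\cO_Y$ generate $\mathfrak c$ over $\nu_*\cO$. The
last two conditions say that the maps
$\mathfrak c\otimes\cK\to\cK/\cA$ and
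$\mathfrak c\otimes\cA\to\cA/t\cA$ vanish. Their targets are finite and
flat over the base, so these conditions define a closed subscheme
$G_\al$ of a relative Quot scheme over $U$. The remaining statements
follow from the properties of $\cG_\al$.
\end{proof}

We put $G_\al=\emptyset$ if $\al$ is not semistable.

\section{Reduction to genus zero}\label{sec:reduction}

\begin{proposition}\label{prop:reduction}
If $\gcd(r,d)=1$, then
$$
 h^{p,q}(M(r,d))=\sum_{w\in\ZZ^g,\ n(w)=p-q}
 b_{p+q-|w|^2}\big(G_{(r,d,w)}\big),
$$
where $b_i$ denotes the $i$-th Betti number.
\end{proposition}

\begin{proof}
Let $f(w)=u^{(|w|^2+n(w))/2}\,v^{(|w|^2-n(w))/2}$. By
(\ref{eqn:handle}) and the $g$-th power of (\ref{eqn:Jacobi}),
$$
 e(\cB_X(r,d))=\sum_w f(w)\,e(\cG_{(r,d,w)})
$$
for all $r$ and $d$, coprime or not. Moreover
$$
 f(w+w')=f(w)f(w')L^{w\cdot w'},\qquad
 \chi(\al,\al')=\chi_X((r,d),(r',d'))+w\cdot w' .
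$$
Multiply (\ref{eqn:HNG}) by $f(w)$ and sum over $w$. The factors
$L^{w\cdot w'}$ cancel, and we find that the quantities
$\sum_wf(w)\,e(\cG^{ss}_{(r,d,w)})$ satisfy the recursion
(\ref{eqn:HNX}). So they are equal to $e(\cB^{ss}_X(r,d))$. In the
coprime case, multiplying by $L-1$ gives
$$
 e(M(r,d))=\sum_wf(w)\,e(G_{(r,d,w)}).
$$
By (\ref{eqn:HNG}) and induction on the rank, $e(G_\al)$ depends only
on $L$. Hence $e(G_\al)=\sum_i b_{2i}(G_\al)L^i$ by Lemma
\ref{lem:projective}, and we compare coefficients.
\end{proof}

We say that $w\in\ZZ^g$, or an integral class $(r,d,w)$, is
\emph{balanced} if $|w_i-w_j|\leq1$ for all $i,j$. Among the vectors
with given $n(w)$, the balanced ones are exactly those which minimize
$|w|^2$. So to find the Hodge diamond we must bound $n(w)$ for all
stable classes, and prove that the balanced classes within the bound
are stable.

\section{The Pell classes}\label{sec:pell}

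This section is purely numerical. Put
$$
 c_k=\cosh(k\theta),\qquad s_k=\frac{\sinh(k\theta)}{\sinh\theta},
$$
and note that $\sinh^2\theta=g-1$. We have
\begin{equation}\label{eqn:trig}
 c_kc_l-(g-1)s_ks_l=c_{l-k},\qquad s_l=s_kc_{l-k}+c_ks_{l-k}.
\end{equation}
As $c_k$ is the value at $\sqrt g$ of the $k$-th Chebyshev polynomial,
$c_k\in\ZZ$ for $k$ even and $c_k\in\sqrt g\,\ZZ$ for $k$ odd.

We use the basic properties of Farey fractions. The \emph{mediant} of
neighbours $a=l_a/k_a<b=l_b/k_b$ is $m=(l_a+l_b)/(k_a+k_b)$, and it is
a neighbour of both. Each non-integer rational is the mediant of a
unique pair of neighbours. All pairs of neighbours arise from the pairs
$(j,j+1)$, $j\in\ZZ$, by repeatedly inserting mediants. Let $\QQ_k$ be
the set of rationals with denominator at most $k$. Consecutive elements
$a<b$ of $\QQ_k$ are neighbours, and $k_a+k_b>k$.

\subsection{The function $\Lambda$}

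\begin{lemma}\label{lem:mu}
There is a unique function $a\mapsto\mu_a$ with $\mu_0=0$ satisfying
\eqref{eqn:mu}. It is strictly increasing, $\mu_{a+1}=\mu_a+1$,
$\mu_{-a}=-\mu_a$, and
\begin{equation}\label{eqn:gap}
 |\mu_a-\mu_b|\geq(g-1)(y_ay_b-1)\qquad\text{for all }a\neq b .
\end{equation}
\end{lemma}

\begin{proof}
As $(g-1)(\coth^2\theta-1)=1$, we must take $\mu_j=j$ for $j\in\ZZ$. If
$m$ is the mediant of $a$ and $b$, the addition formula
$y_m(y_a+y_b)=y_ay_b+1$ gives
$$
 (y_ay_m-1)+(y_my_b-1)=y_ay_b-1 .
$$
So if (\ref{eqn:mu}) holds for $(a,b)$, there is a unique $\mu_m$ for
which it holds for $(a,m)$ and $(m,b)$. This proves existence and
uniqueness, and the symmetries follow from uniqueness. The function is
increasing on each $\QQ_k$, since $y_a>1$.

For (\ref{eqn:gap}), assume $k_a\leq k_b$, and let $a'$ be the element
of $\QQ_{k_b}$ next to $a$ in the direction of $b$. Then
$y_{a'}\geq y_b$, so
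$$
 |\mu_a-\mu_b|\geq|\mu_a-\mu_{a'}|=(g-1)(y_ay_{a'}-1)\geq(g-1)(y_ay_b-1).
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main-2}]
Since $y_ay_b-1>(y_a-1)+(y_b-1)$, the intervals $I_a$ are disjoint by
(\ref{eqn:gap}). Also $I_{a+1}=I_a+1$. Put $z=\exp(-2\theta)$ and let
$\varphi$ be Euler's function. The total length of the $I_a$, for
$a\in\QQ/\ZZ$, is
$$
 4(g-1)\sum_{k\geq1}\varphi(k)\frac{z^k}{1-z^k}
 =4(g-1)\frac{z}{(1-z)^2}=\frac{g-1}{\sinh^2\theta}=1 .
$$
So their union has full measure. As $(g-1)\coth\theta=\sqrt{g(g-1)}$,
we have $\Lambda_a(x)<\sqrt{g(g-1)}$ exactly when $x\in I_a$. Hence
$\Lambda=\Lambda_a$ on $I_a$, and $\Lambda\geq\sqrt{g(g-1)}$ outside
$\bigcup I_a$. The functions $\Lambda_a$ have Lipschitz constant at
most $\coth\theta$, so $\Lambda$ is continuous. As $\bigcup I_a$ is
dense, $\Lambda\leq\sqrt{g(g-1)}$ everywhere.
\end{proof}

\subsection{Bases of Pell classes}

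Let $\ee_1,\dots,\ee_g$ be the standard basis of $\RR^g$, and
$\one=\sum\ee_i$. For $a\in\QQ$ with denominator $k$, put
$$
 \pi_a=\Big(s_k,\ s_k\mu_a,\ \frac{c_k}{\sqrt g}\,\one\Big).
$$
For $a,b$ with denominators $k,l$ we have
\begin{equation}\label{eqn:pipi}
 B(\pi_a,\pi_b)=c_{l-k}=s_ks_l\,(g-1)(y_ay_b-1),\qquad
 \la\pi_a,\pi_b\ra=s_ks_l\,(\mu_b-\mu_a).
\end{equation}
So $\chi(\pi_b,\pi_a)=0$ for neighbours $a<b$.

\begin{definition}
If $k=k_a$ is odd, let $\cP_a=\{\pi_a\}$. If $k$ is even, let $\cP_a$
consist of the $g$ vectors
$$
 P_{a,i}=\frac{\pi_a}{\sqrt g}
 +(-1)^{k/2}\Big(0,\ 0,\ \ee_i-\frac1g\one\Big),\qquad 1\leq i\leq g .
$$
We call the elements of $\cP_a$ \emph{Pell classes} of \emph{index} $k$.
\end{definition}

The elements of $\cP_a$ have rank $r_k$ and slope $\mu_a$. They are
orthonormal for $B$ and for $\chi$, and their sum is a positive
multiple of $\pi_a$. Their common value of $n(w)$ is
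$n_k=\sqrt g\,c_k$ for $k$ odd, and $n_k=c_k$ for $k$ even. Thus
$g\leq n_k\leq gr_k$, because $n_k/(gr_k)=\tanh\theta/\tanh(k\theta)$,
and
\begin{equation}\label{eqn:pell}
 n_k^2-g(g-1)r_k^2=\begin{cases}g&\text{for $k$ odd,}\\
 1&\text{for $k$ even.}\end{cases}
\end{equation}

It is convenient to add a symbol $-\infty$ with denominator $0$, and to
put $\pi_{-\infty}=(0,-\sqrt g,\one/\sqrt g)$. The formula above then
gives $P_{-\infty,i}=(0,-1,\ee_i)$. We do not count these vectors as
Pell classes. Note that
\begin{equation}\label{eqn:infty}
 \chi\big((r,d,w),P_{-\infty,i}\big)=w_i-r .
\end{equation}

\begin{lemma}\label{lem:basis}
All Pell classes are integral and balanced. Let $a<b$ be neighbours
with mediant $m$. Then each $\be\in\RR^{g+2}$ can be written uniquely as
\begin{equation}\label{eqn:expansion}
 \be=\sum_{P\in\cP_m}t_P\,P-\sum_{P\in\cP_a\cup\cP_b}t_P\,P ,
\end{equation}
and the coefficients are as follows.
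\begin{enumerate}
\item $t_P=-\chi(\be,P)$ for $P\in\cP_a$, and $t_P=-\chi(P,\be)$ for
$P\in\cP_b$.
\item Let $\bar m=(l_a-l_b)/(k_a-k_b)$, which is read as $-\infty$ if
$k_a=k_b=1$. There is a bijection $P\mapsto\bar P$ from $\cP_m$ to
$\cP_{\bar m}$ with the following property. If $k_a\geq k_b$, then
$\bar m<a$ and $t_P=-\chi(\be,\bar P)$. If $k_a<k_b$, then $\bar m>b$
and $t_P=-\chi(\bar P,\be)$.
\end{enumerate}
In particular, the $t_P$ are integers if $\be$ is integral.
\end{lemma}

\begin{proof}
Exactly one of $k_a,k_b,k_m$ is even, so $\cP_a\cup\cP_m\cup\cP_b$ has
$g+2$ elements. The vectors $(0,0,\ee_i-\frac1g\one)$ are
$\chi$-orthogonal to $\pi_a,\pi_m,\pi_b$ on both sides. So for
$P\neq P'$ in this set with $\mu(P)\geq\mu(P')$ we have $\chi(P,P')=0$,
while $\chi(P,P)=1$. Hence the set is a basis, and (1) holds.

The map $(r,d,w)\mapsto(r,-d,w)$ transposes $\chi$ and sends $\cP_a$ to
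$\cP_{-a}$. So for (2) we may assume $k_a\geq k_b$. If $k_a>k_b$, then
$\bar m<b$ are neighbours with mediant $a$. Therefore
\begin{equation}\label{eqn:orth}
 \chi(Q,R)=0\qquad\text{for }Q\in\cP_a\cup\cP_b,\ R\in\cP_{\bar m}.
\end{equation}
If $k_a=k_b=1$, this follows from (\ref{eqn:infty}). We claim that
$$
 \pi_m+\pi_{\bar m}=2c_{k_b}\,\pi_a .
$$
The ranks and the $w$-components agree by the addition formulas. Both
sides are killed by $\chi(\pi_b,\cdot)$, and so the degrees agree too.

If $k_m$ is odd, take $\bar P=\pi_{\bar m}$. Then $k_a$ and $k_b$ have
opposite parities, and $c_{k_b}\pi_a$ is an integer multiple of
$\sum_{Q\in\cP_a}Q$. If $k_m$ is even, take
$\bar P_{m,i}=P_{\bar m,i}$. Then $k_a,k_b$ are odd, so
$k_m-k_{\bar m}\equiv2\pmod 4$, and
$P+\bar P=2(c_{k_b}/\sqrt g)\,\pi_a$. In both cases
\begin{equation}\label{eqn:mutation}
 P+\bar P\in\ZZ\cdot\sum_{Q\in\cP_a}Q .
\end{equation}
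By (\ref{eqn:orth}) and (\ref{eqn:mutation}),
$\chi(P',\bar P)=-\chi(\bar P',\bar P)=-\delta_{P,P'}$ for
$P,P'\in\cP_m$. This proves (2).

The classes $(1,j,\one)$ of index $1$ and the $P_{-\infty,i}$ are
integral. So all Pell classes are integral, by (\ref{eqn:mutation}) and
induction on the index. They are balanced by their definition.
\end{proof}

\begin{lemma}\label{lem:rounding}
Let $\al$ be a balanced class of positive rank, and let $a\in\QQ$. Each
of the three conditions
$$
 B(\al,P)\geq0,\qquad B(\al,P)\leq0,\qquad
 \al\text{ is compatible with }P
$$
holds for all $P\in\cP_a$ if it holds with $\pi_a$ in place of $P$. In
particular, Pell classes of different slopes are compatible.
\end{lemma}

\begin{proof}
The integers $B(\al,P)$, $P\in\cP_a$, differ from each other by at most
$1$, and the integer $\la\al,P\ra$ does not depend on $P$. If integers
which differ by at most $1$ have sum $\geq0$ (resp.\ $\le0$), then all
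of them are $\geq0$ (resp.\ $\le0$). This proves the first statement.
A class in $\cP_b$, $b\neq a$, is compatible with $\pi_a$ by
(\ref{eqn:gap}) and (\ref{eqn:pipi}), which proves the second.
\end{proof}

For $\al=(r,d,w)$ of positive rank and $k=k_a$, we have
\begin{equation}\label{eqn:Bpi}
 B(\al,\pi_a)=\frac{c_k}{\sqrt g}\,n(w)-(g-1)s_k\,r .
\end{equation}
Since $\sqrt g\,s_k/c_k=\tanh(k\theta)/\tanh\theta$, it follows that
\begin{equation}\label{eqn:tent}
 \al\text{ is compatible with }\pi_a\iff n(w)\leq r\Lambda_a(d/r).
\end{equation}

\begin{lemma}\label{lem:pairing}
Let $P,Q$ be Pell classes of indices $k\leq l$. Then
$B(P,Q)\leq r_l/r_k$. If $k<l$, then $B(P,Q)\geq1$, and hence
$r_k\leq r_l$.
\end{lemma}

\begin{proof}
If $k=l$, then $B(P,Q)\in\{0,1\}$, as $B$ does not involve the degree.
Let $k<l$ and $c=c_{l-k}$. By (\ref{eqn:trig}), $s_l/s_k\geq c$. Since
$B(P,Q)$ is an integer, the lower bound only requires it to be
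positive.

If $k,l$ are odd, then $B(P,Q)=c$ and $r_l/r_k=s_l/s_k$. If just one of
them is even, then $B(P,Q)=c/\sqrt g$ and
$r_l/r_k\geq s_l/(\sqrt g\,s_k)$. If both are even, then
$|B(P,Q)-c/g|<1$ and $c\geq c_2=2g-1$. So $0<B(P,Q)<c$, while
$r_l/r_k=s_l/s_k$.
\end{proof}

\section{Existence of semistable objects}\label{sec:existence}

The key point is that the Pell classes confine all other stable
classes, balanced or not, to explicit simplicial cones.

\begin{lemma}\label{lem:cone}
Let $k\geq1$, and assume that all Pell classes of index at most $k$ are
stable. Let $\be$ be a stable class which is not a Pell class. Then
$\be=\be^+-\be^-$, where $\be^+$ is a sum of Pell classes of index
greater than $k$, and $\be^-$ is a possibly empty sum of Pell classes
of index at most $k$.
\end{lemma}

\begin{proof}
Choose consecutive $a<b$ in $\QQ_k$ with
$\mu_a\leq\mu(\be)\leq\mu_b$, and expand $\be$ as in
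(\ref{eqn:expansion}). We have $k_m>k$ and $k_a,k_b,k_{\bar m}\leq k$.
By Lemma \ref{lem:compatible}, $\be$ is compatible with the elements of
$\cP_a$ and $\cP_b$, and with those of $\cP_{\bar m}$ if
$\bar m\neq-\infty$. By Lemma \ref{lem:basis}, this says that all
$t_P\geq0$. If $\bar m=-\infty$, the coefficients for $\cP_m$ are
non-negative by (\ref{eqn:infty}).
\end{proof}

\begin{proposition}\label{prop:pell-stable}
All Pell classes are stable.
\end{proposition}

\begin{proof}
A Pell class of index $k$ is balanced and $0\le n_k\leq gr_k$, so it
satisfies $0\leq w_i\leq r_k$. We argue by induction on $k$. For $k=1$
the rank is one, and every GPB of rank one is stable. Let $P\in\cP_m$
have index $k\geq2$.

Suppose that $P$ is not semistable. Proposition \ref{prop:criterion}
gives a stable class $\be$, with $r(\be)<r_k$ and
$\mu(\be)\neq\mu(P)$, which is not compatible with $P$. In particular
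$B(P,\be)\geq1$. By Lemma \ref{lem:rounding}, $\be$ is not a Pell
class. So Lemma \ref{lem:cone}, applied with $k-1$, gives
$\be=\be^+-\be^-$, where the summands of $\be^+$ have index $\geq k$
and those of $\be^-$ have index $<k$. By Lemma \ref{lem:pairing},
$$
 r(\be^+)\geq r_k\,B(P,\be^+),\qquad r(\be^-)\leq r_k\,B(P,\be^-).
$$
Hence $r(\be)\geq r_kB(P,\be)\geq r_k$, a contradiction.

So there is a semistable GPB of class $P$. Let $\be_1,\dots,\be_s$ be
the classes of its stable factors, and write $m$ as the mediant of
$a<b$. Each $\be_j$ has slope $\mu_m$. By induction and Lemma
\ref{lem:compatible}, its coefficients $t_Q$ in (\ref{eqn:expansion})
are non-negative for $Q\in\cP_a\cup\cP_b$. As $\sum\be_j=P$, these
coefficients all vanish. So each $\be_j$ is an integer combination of
$\cP_m$, and its rank is a multiple of $r_k$. Therefore $s=1$.
\end{proof}

\begin{theorem}\label{thm:existence}
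Let $\al=(r,d,w)$ be an integral class with $r\geq1$.
\begin{enumerate}
\item If $\al$ is stable and is not a Pell class, then
$n(w)\leq r\Lambda(d/r)$.
\item If $\al$ is balanced and $0\leq n(w)\leq r\Lambda(d/r)$, then
$\al$ is semistable.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Proposition \ref{prop:pell-stable} and Lemma
\ref{lem:compatible}, $\al$ is compatible with every Pell class.
Summing over $\cP_a$, it is compatible with every $\pi_a$. Now use
(\ref{eqn:tent}).

(2) Put $\eta=n(w)/\big(r\sqrt{g(g-1)}\big)$. By Theorem
\ref{thm:main-2} and the irrationality of $\sqrt{g(g-1)}$, we have
$0\leq\eta<1$. As $w$ is balanced, it follows that $0\leq w_i\leq r$.
By Proposition \ref{prop:criterion}, it is enough to show that $\al$ is
compatible with every stable class $\be=(r',d',w')$. If $\be$ is a Pell
class, this follows from (\ref{eqn:tent}) and Lemma \ref{lem:rounding}.
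Otherwise we show that $B(\al,\be)\leq0$.

Choose $k\geq0$ with $\tanh(k\theta)\leq\eta<\tanh((k+1)\theta)$. If
$k=0$, then $n(w)<(g-1)r$. As $w_i\geq0$ and $w_i'\leq r'$, we get
$w\cdot w'\leq n(w)r'<(g-1)rr'$, as required.

Let $k\geq1$. By (\ref{eqn:Bpi}), $B(\al,\pi_a)$ has the sign of
$\eta-\tanh(k_a\theta)$. So by Lemma \ref{lem:rounding},
$B(\al,P)\geq0$ for the Pell classes $P$ of index at most $k$, and
$B(\al,P)\leq0$ for those of index greater than $k$. Writing
$\be=\be^+-\be^-$ as in Lemma \ref{lem:cone}, we obtain
$$
 B(\al,\be)=B(\al,\be^+)-B(\al,\be^-)\leq0 .
$$
\end{proof}

\section{Hodge diamond of the moduli space of stable bundles}
\label{sec:diamond}

From now on $\gcd(r,d)=1$, so a class $(r,d,w)$ is stable if and only
if it is semistable. For $n\geq0$ let $\sigma(n)=|w|^2$, where $w$ is
balanced and $n(w)=n$. Then $\sigma(n+1)-\sigma(n)=2\lfloor n/g\rfloor+1$,
and so
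\begin{equation}\label{eqn:sigma}
 \sigma(n+g)=g+n+2\gamma(n).
\end{equation}

\begin{theorem}\label{thm:M}
Let $n=p-q\geq0$. Then $h^{p,q}(M(r,d))\neq0$ if and only if
$$
 n\leq\ell(r,d)+g\qquad\text{and}\qquad
 \sigma(n)\leq p+q\leq2\dim M(r,d)-\sigma(n).
$$
If $n\leq\ell(r,d)+g$ and $p+q=\sigma(n)$, then
$h^{p,q}(M(r,d))=\binom gj$, where $j$ is the remainder of $n$
modulo $g$.
\end{theorem}

\begin{proof}
There is a Pell class of rank $r$ and degree $d$ exactly when $(r,d)$
is exceptional. In that case let $d/r=\mu_a$ and $k=k_a$. By Theorem
\ref{thm:main-2},
$$
 r\Lambda(d/r)=r_k\Lambda_a(\mu_a)=\frac{g(g-1)r_k^2}{n_k}.
$$
By (\ref{eqn:pell}) and $n_k\geq g$, the integer part of this number is
$n_k-1$. So $n_k=\ell(r,d)+g$.

Therefore, whether $(r,d)$ is exceptional or not, Theorem
\ref{thm:existence} and Proposition \ref{prop:pell-stable} give the
following. No class $(r,d,w)$ with $n(w)>\ell(r,d)+g$ is stable, and
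every balanced class with $0\leq n(w)\leq\ell(r,d)+g$ is stable.

By Proposition \ref{prop:reduction}, $h^{p,q}=0$ if $n>\ell(r,d)+g$ or
$p+q<\sigma(n)$. If $n\leq\ell(r,d)+g$ and $p+q=\sigma(n)$, only the
$\binom gj$ balanced vectors contribute, and each contributes
$b_0(G_{(r,d,w)})=1$. Poincar\'e duality and the hard Lefschetz theorem
give the remaining statements.
\end{proof}

We can now prove the first main result.

\begin{proof}[Proof of Theorem \ref{thm:main-1}]
Write $M=M(r,d)$ and $N=N(r,d)$. If $h^{p,q}(N)\neq0$ with
$n=p-q\geq0$, then $h^{p+g,q}(M)\neq0$ by (\ref{eqn:MN}). Theorem
\ref{thm:M} and (\ref{eqn:sigma}) give $n\leq\ell(r,d)$ and
$q\geq\gamma(n)$.

Conversely, let $0\leq n\leq\ell(r,d)$, $q=\gamma(n)$ and $p=n+q$. By
Theorem \ref{thm:M} and (\ref{eqn:MN}),
$$
 \binom gj=h^{p+g,q}(M)=\sum_{i,i'\geq0}\binom gi\binom g{i'}\,
 h^{p+i,\,q-i'}(N).
$$
By the first paragraph, a non-zero term requires
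$\gamma(n)-i'\geq\gamma(n+i+i')$. As $\gamma$ is strictly increasing,
this forces $i=i'=0$. So $h^{n+\gamma(n),\gamma(n)}(N)=\binom gj$.
Poincar\'e duality and the hard Lefschetz theorem on $N$ complete the
proof.
\end{proof}

Recall from \cite{AB,EK} that the ring $H^*(N(r,d),\CC)$ is generated
by the K\"unneth components of the Chern classes of a universal bundle.
The even generators have types $(p,p)$. For each $2\leq j\leq r$ there
are $g$ odd generators of type $(j,j-1)$, together with their complex
conjugates.

\begin{corollary}\label{cor:final}
Let $\gcd(r,d)=1$.
\begin{enumerate}
\item The largest number of generators of types $(j,j-1)$,
$2\leq j\leq r$, with non-zero product in $H^*(N(r,d),\CC)$ is
$\ell(r,d)$.
\item Let $Z_1,\dots,Z_s$ be smooth projective varieties. Suppose that
the rational Chow motive of $N(r,d)$ is a direct summand of a sum of
Tate twists of their motives, or that $D^b(N(r,d))$ has a
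semiorthogonal decomposition with components $D^b(Z_i)$. Then
$\dim Z_i\geq\ell(r,d)$ for some $i$.
\end{enumerate}
\end{corollary}

\begin{proof}
A product of $n$ such generators has $p-q=n$, so it vanishes for
$n>\ell(r,d)$. On the other hand, there is a non-zero monomial in the
generators with $p-q=\ell(r,d)$, and it has at least $\ell(r,d)$
factors of this kind. This proves (1).

In both cases of (2), the space $\bigoplus_{p-q=n}H^{p,q}(N(r,d))$
embeds in the sum of the corresponding spaces for the $Z_i$. For
derived categories this follows from the Hochschild--Kostant--Rosenberg
theorem and the additivity of Hochschild homology \cite{Ku}. Take
$n=\ell(r,d)$.
\end{proof}

\end{document}
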